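\documentclass[twoside,a4paper,10pt]{amsart}
\usepackage{times,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}
\newcommand{\bY}{\mathbf Y}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\rk}{\operatorname{rk}}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}

\title[Closed geodesics in stationary spacetimes]{Infinitely many closed geodesics\\ in spatially compact stationary spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Lorentzian manifold of dimension three or four with a complete timelike Killing vector field and a compact Cauchy surface has infinitely many geometrically distinct closed geodesics. No topological or nondegeneracy assumption is made. In higher dimensions the same conclusion holds if the Cauchy surface is covered by a homotopy sphere, or if its fundamental group is infinite abelian; the latter case was conjectured by Javaloyes, de Lima and Piccione \cite{JLP}. For spheres, the proof studies the effect of double iteration on the loop homology of a one-parameter family of Finsler metrics.
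\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The action functional of a Lorentzian manifold has no critical points of finite index, so Morse theory does not apply to it directly. The situation improves if $(M,\mathfrak g)$ has a complete timelike Killing vector field $\mathcal K$ and a compact Cauchy surface $S$. We then call $M$ a \emph{spatially compact stationary spacetime}. The conservation law of $\mathcal K$ eliminates the time coordinate, and closed geodesics become the critical points of a functional $f$ on the free loop space of $S$ which is bounded from below and satisfies the Palais--Smale condition \cite{BMP,CFS,Mas}. Two closed geodesics are \emph{geometrically distinct} if the flow of $\mathcal K$ does not carry the image of one onto the image of the other. The basic question is whether there are infinitely many of them when $\dim S\ge2$. For products $\R\times S$ this is the classical Riemannian problem.

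Masiello \cite{Mas} found one closed geodesic. Biliotti, Mercuri and Piccione \cite{BMP}, extending the theorem of Gromoll and Meyer \cite{GM}, found infinitely many when $S$ is simply connected and its free loop space has unbounded Betti numbers. This hypothesis is never satisfied if $\dim M\le4$. Javaloyes, de Lima and Piccione \cite{JLP} developed the iteration theory of the Morse index of $f$ and obtained infinitely many closed geodesics under assumptions of hyperbolicity and on the fundamental group. They conjectured that the theorem of Bangert and Hingston \cite{BH} on infinite abelian fundamental groups extends to this setting. In the Riemannian case, the two-sphere was settled by Bangert \cite{Ban} and Franks \cite{Fra}. Higher dimensional spheres were treated only recently, in the preprint \cite{OAI}, which together with \cite{RT} covers all closed three-manifolds. Chen, Deng and Zhang \cite{CDZ} have extended that result to projective spaces.

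In this paper we answer the question in the physical dimension. We will show (Theorem~\ref{thm:main}) that \emph{every spatially compact stationary spacetime of dimension three or four has infinitely many geometrically distinct closed geodesics}. In higher dimensions the same holds if $S$ is covered by a homotopy sphere, or if $\pi_1(S)$ is residually finite and has a subgroup of finite index that maps onto $\Z$. The last case contains the conjecture of \cite{JLP}, and it is a fairly direct adaptation of \cite{BH}. Almost all of the work concerns spheres. For product metrics it gives a single proof of the sphere theorems of \cite{Ban,Fra,OAI}, none of which is used.

The Riemannian proofs in \cite{OAI,CDZ} rest on a uniform filling property: a cycle in a sublevel which bounds in the loop space already bounds at a level that is higher by a fixed constant. This comes from the additivity of length under concatenation, which fails in a stationary spacetime, because two loops generally have different momenta. We restore additivity by making the momentum $\kappa$ an independent variable. This gives a family of Randers metrics $F_\kappa$ on $S$, and for each of them the loop homology of degree $d$ appears at a level $\alpha(\kappa)d+O(1)$. However, we have no control on the shape of the function $\alpha$. Whenever one of its sublevels is disconnected, $f$ has homology classes whose lifetime is finite and proportional to their degree, so that uniform filling is false. Moreover, assuming that $M$ has finitely many closed geodesics gives no such finiteness for any single $F_\kappa$.

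Under that assumption we attach an integer $B$ to each sublevel of $f$. It is the total Betti number, minus the contribution of the long-lived classes. These are counted by cocycles when a component of a sublevel of $\alpha$ is born, and by chains when two components merge. We prove that $B$ is bounded from above (Lemma~\ref{lem:bounded}) and does not decrease when the level is doubled (Proposition~\ref{prop:doubling}). Hence $B$ is constant on arbitrarily long intervals of levels. Now each closed geodesic can be attached to a sublevel with only \emph{one} of its two orientations, and the doubling inequality holds for the resulting space as well. It follows that, in every other degree, the two orientations kill independent classes. This turns out to be incompatible with the action of $\mathrm O(2)$ on the loop space of a sphere.

The idea of propagating the maximum of a bounded integer by a Smith inequality is not ours. It is used by \c Cineli, Ginzburg and G\"urel \cite{CGG} for Reeb flows, after work of Shelukhin \cite{She}, and by \cite{OAI,CDZ} for Riemannian geodesics, with a different integer and a different final contradiction. For a single Riemannian metric on $S^n$, Proposition~\ref{prop:mean} consists of the resonance theorem of Hingston and Rademacher \cite{HR} and the filling theorem of \cite{OAI,CDZ}. We include a proof because we need it for Finsler metrics, with constants independent of $\kappa$.
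\smallskip

Sections~\ref{sec:family}, \ref{sec:double} and \ref{sec:towers} deal with a functional on the loop space of $S$ and make no reference to Lorentzian geometry. Section~\ref{sec:family} introduces the metrics $F_\kappa$ and the function $\alpha$. Section~\ref{sec:double} makes the estimates equivariant for the rotation by half a period. Section~\ref{sec:towers} contains the central argument. The applications to spacetimes are in Section~\ref{sec:lorentz}, and some open questions are collected at the end.

\section{On a family of Finsler metrics}\label{sec:family}

\subsection{The basic setup}\label{sub:setup}
Our data are:
\begin{itemize}
\item[(a)] a closed connected Riemannian manifold $S$ of dimension $n\ge2$, with norm $|\cdot|$;
\item[(b)] a smooth function $\beta>0$ on $S$;
\item[(c)] a smooth one-form $\omega$ on $S$ with $\beta|\omega|^2<1$.
\end{itemize}
On $\Lambda=H^1(\R/\Z,S)$ define
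\begin{equation}\label{eq:f}
Q(x,\lambda)=\int_0^1\Big[|\dot x|^2-2\lambda\,\omega(\dot x)+\frac{\lambda^2}{\beta(x)}\Big]\mathrm ds,
\qquad f(x)=\min_{\lambda\in\R}Q(x,\lambda).
\end{equation}
By (c) and the Cauchy--Schwarz inequality, $f$ is bounded above and below by positive multiples of $\int|\dot x|^2$. Thus the minimum point satisfies $|\lambda|\le\kappa_*\sqrt{f(x)}$ for some constant $\kappa_*>0$. For $\kappa\in I=[-\kappa_*,\kappa_*]$, let $\ell_\kappa$ be the length functional of the Randers metric
\[F_\kappa(v)=\sqrt{1+\kappa^2/\beta}\;|v|-\kappa\,\omega(v).\]
We will use three kinds of sublevels, all empty for $t\le0$:
\[Z(t)=\{\sqrt f<t\},\qquad \Lambda_\kappa^t=\{\ell_\kappa<t\},\qquad X(t)=\{(x,\kappa)\in\Lambda\times I:\ell_\kappa(x)<t\}.\]
The group $\mathrm O(2)$ acts on $\Lambda$. Set $(\sigma x)(s)=x(s+\frac12)$ and $(rx)(s)=x(-s)$. Letting reflections change the sign of $\kappa$, we get an action on $X(t)$. The fixed points of $\sigma$ are the double iterates. We always identify the fixed sets of $\sigma$ in $\Lambda$, $Z(t)$, $\Lambda^t_\kappa$, $X(t)$ with $\Lambda$, $Z(t/2)$, $\Lambda_\kappa^{t/2}$, $X(t/2)$, respectively.

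\begin{lem}\label{lem:models}
There are increasing $\mathrm O(2)$-spaces $P(t)$ and equivariant maps \[X(t)\longleftarrow P(t)\longrightarrow Z(t),\] compatible with inclusions and with double iteration, that are $\langle\sigma,r\rangle$-homotopy equivalences. The two resulting maps $P(t)\to\Lambda$ are homotopic. Moreover, $\min_\kappa\ell_\kappa\le\sqrt f$.
\end{lem}
\begin{proof}
For a positive continuous function $w$ on $\R/\Z$ set
\[\mathcal A(x,\kappa,w)=\int_0^1\Big[\frac{|\dot x|^2}{2w}+\frac w2\Big(1+\frac{\kappa^2}{\beta(x)}\Big)-\kappa\,\omega(\dot x)\Big]\mathrm ds,\qquad P(t)=\{\mathcal A<t\}.\]
As a function of $w$, $\mathcal A$ is convex with infimum $\ell_\kappa(x)$. So $P(t)$ projects onto $X(t)$ with convex fibers.

Write $w=\tau\dot\varphi$, where $\tau=\int_0^1w$ and $\int_0^1(\varphi(s)-s)\,\mathrm ds=0$, and put $y=x\circ\varphi^{-1}$, $\lambda=\kappa\tau$. In the coordinates $(y,\lambda,\tau,\varphi)$ the last three variables range over a convex set, and
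\[\mathcal A=\frac{Q(y,\lambda)}{2\tau}+\frac\tau2 .\]
This is convex in $(\lambda,\tau)$, with infimum $\sqrt{f(y)}$. So $P(t)$ also projects onto $Z(t)$ with convex fibers.

In both cases $P(t)$ is open in the product of the base with a convex set. A partition of unity gives a section, which we average over $\langle\sigma,r\rangle$, and $P(t)$ retracts linearly onto it. Interpolating between $\varphi$ and the identity gives the homotopy between the two maps to $\Lambda$. Taking $w$ constant gives the last inequality.
\end{proof}

We will transfer homology classes between $X(t)$ and $Z(t)$ without further comment. The same convexity argument replaces $\ell_\kappa$ by the square root of the energy $\int F_\kappa(\dot x)^2$. Morse's retraction onto broken geodesics then shows that $\Lambda_\kappa^t$ and $X(t)$, hence $Z(t)$, have the $\sigma$-homotopy type of finite dimensional manifolds.

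\subsection{Bounded homotopies}
\emph{From now until the end of Section~\ref{sec:towers}, $S$ is a homotopy sphere.} Coefficients are in $\F$. The letter $C$ denotes constants that may increase from one occurrence to the next. They never depend on $\kappa$, on levels, on degrees, or on the classes under consideration.

Fix $\kappa$ and omit it from the notation. A space of curves $E$ is filtered by the sets $E^t=\{\ell<t\}$; on a product we add the lengths. A map or a homotopy, of filtered spaces or of filtered complexes, is \emph{bounded} if it raises the filtration by at most $C$. A class in $H_*(E^t)$ or in $H_*(E,E^t)$ is \emph{negligible} if it vanishes when $t$ is replaced by $t+C$. We write $y\approx y'$ if $y-y'$ is negligible.

Let $\Omega\subset\Lambda$ be the space of loops based at a point $p$, and let $\Sigma=S^{n-1}$. A smooth homotopy equivalence from $S^n$, seen as the reduced suspension of $\Sigma$, to $S$ makes each $z\in\Sigma$ a loop in $\Omega$. The Pontryagin ring is $H_*(\Omega)=\F[U]$, where $U=[\Sigma]$ has degree $n-1$. We use four evaluation maps $E\to S$, with fiber $E_p$ over $p$:
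\begin{itemize}
\item[(i)] the end point, on the space of paths starting at $p$, with fiber $\Omega$;
\item[(ii)] $x(\frac12)$ on $\Omega$, with fiber $\Omega\times\Omega$;
\item[(iii)] $x(0)$ on $\Lambda$, with fiber $\Omega$;
\item[(iv)] $x(0)$ on $\cF=\{x\in\Lambda:x(0)=x(\frac12)\}$, with fiber $\Omega\times\Omega$.
\end{itemize}

\begin{lem}\label{lem:wang}
In each case $C_*(E)/C_*(E_p)$ is boundedly homotopy equivalent to $C_{*-n}(E_p)$, and in case {\rm(iv)} the equivalence is $\sigma$-equivariant. In case {\rm(iii)} the boundary map is $y\mapsto Uy+yU$. In case {\rm(ii)} it sends $w$ to the sum $\mathfrak dw$ of the images of $w\times U$ under $(x,y,z)\mapsto(xz,y)$ and $(x,y,z)\mapsto(x,zy)$.
\end{lem}
\begin{proof}
An element of $E$ is transported along a path of $S$ by inserting that path, and where needed its reverse, at the times of evaluation. The usual proof of the Wang sequence uses transport along a contraction to $p$ of the complement of a small ball, excision, and transport along the radii of the ball. These are compact families of smooth paths. Hence the transports, and the homotopies that cancel a path against its reverse, are bounded. Reparametrization, subdivision, and the Eilenberg--Zilber maps for a product with the ball preserve the filtration. In case (iv) all these operations commute with $\sigma$.

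The boundary map is induced by transport along the loops $z\in\Sigma$. This is $(x,y)\mapsto(xz,z^{-1}y)$ in case (ii) and $x\mapsto z^{-1}xz$ in case (iii). The formulas follow, since the diagonal of $\Sigma$ represents $[\Sigma]\times1+1\times[\Sigma]$ and the loops $z^{-1}$ also represent $U$.
\end{proof}

\subsection{The mean level}

\begin{prop}\label{prop:mean}
There is a continuous even function $\alpha:I\to\left]0,\infty\right[$ such that, for $E=\Omega$ and for $E=\Lambda$, filtered by $\ell_\kappa$:
\begin{itemize}
\item[(a)] if $t\le\alpha(\kappa)d-C$, every class in $H_d(E^t)$ is negligible;
\item[(b)] if $t\ge\alpha(\kappa)d+C$, every class in $H_d(E,E^t)$ is negligible;
\item[(c)] the map $H_d(E^t)\to H_d(E)$ is zero in the range of {\rm(a)} and onto in the range of {\rm(b)}, and for all $t$ its kernel consists of negligible classes.
\end{itemize}
\end{prop}
\begin{proof}
By the exact sequence of the pair, (c) is equivalent to (a) and (b) together; note that a bounded increase of $t$ leads from the end of one range into the other. Properties (a) and (b) are stable under extensions of filtered complexes, so they pass from $\Omega$ to $\Lambda$ by Lemma~\ref{lem:wang}. It remains to prove (c) for $\Omega$.

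\emph{Step 1.} The nonempty sublevels of the path space are contractible. By case (i) of Lemma~\ref{lem:wang}, every reduced class in $H_d(\Omega^t)$ with $d<n-1$ is negligible.

\emph{Step 2.} The concatenation $\Omega\times\Omega\to\Omega$ has the homotopy section $x\mapsto(x,p)$. So, by case (ii), the kernel of $\mathfrak d$ is negligible. For $x\in H_d(\Omega^t)$, concatenation kills $x\times1+1\times x$. Thus there is a class $x^\vee$ of degree $d-n+1$ in $(\Omega\times\Omega)^{t+C}$, unique up to $\approx$, with
\[\mathfrak d x^\vee=x\times1+1\times x.\]
(This is a form of the coproduct of Goresky and Hingston \cite{GH}.) For classes $w$ in $(\Omega\times\Omega)^t$ and $a$ in $\Omega^{t'}$, let $a\cdot w$, $w\cdot a$ and $w\langle a\rangle$ be the images of $w\times a$ under the maps that send $(x,y,z)$ to $(zx,y)$, $(x,yz)$ and $xzy$. They have level $t+t'$. We have
\[xa+ax=(\mathfrak dx^\vee)\langle a\rangle=x^\vee\langle Ua+aU\rangle .\]
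Taking $a=U$ shows that $U$ commutes with every class up to $\approx$. The same identity then gives $xa\approx ax$ for all $x$ and $a$. Applying $\mathfrak d$, one checks that $(xa)^\vee\approx x\cdot a^\vee+x^\vee\cdot a$. Therefore, at level $t+t'+C$,
\begin{equation}\label{eq:leibniz}
x\cdot a^\vee+x^\vee\cdot a= a\cdot x^\vee+a^\vee\cdot x .
\end{equation}

\emph{Step 3.} Let $c_k$ be the infimum of the levels at which $U^k$ is represented, so that $c_{i+k}\le c_i+c_k$. Let $k\ge1$ and let $a$ represent $U^k$ at level $c_k+1$. Choose $\psi\in H^{(k-1)(n-1)}(\Omega,\Omega^{c_{k-1}})$ with $\psi(U^{k-1})=1$. For $w$ in $(\Omega\times\Omega)^t$, cap $w$ with the pull-back of $\psi$ from the second factor and project to the first. The cap product is supported where the second loop has length $>c_{k-1}-1$, so the result $w/\psi$ has level $t-c_{k-1}+1$. We have $(y\cdot w)/\psi=y\,(w/\psi)$. Also $(w\cdot y)/\psi=0$ if $\deg y>\deg\psi$, because this amounts to capping $w$ with a class of negative degree.

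If $d\ge k(n-1)$, then \eqref{eq:leibniz} gives $x\,(a^\vee/\psi)=a\,(x^\vee/\psi)$ at level $t+C$. In $\Omega\times\Omega$ we have $a^\vee=\sum_iU^i\times U^{k-1-i}$, so $a^\vee/\psi\approx1$ by Step~1. Hence
\begin{equation}\label{eq:divide}
x\approx ay\qquad\text{for some }y\in H_{d-k(n-1)}(\Omega^{t-c_k+C}).
\end{equation}
If $x$ vanishes in $\Omega$, so does $y$. Taking $k$ maximal, Step~1 shows that $y$, hence $x$, is negligible. If $x$ represents $U^{i+k}$, then $y$ represents $U^i$, so $c_i+c_k\le c_{i+k}+C$. By Fekete's lemma, $|c_k-\alpha k(n-1)|\le C$ for some $\alpha=\alpha(\kappa)$. This proves (c).

Cutting loops into short arcs of equal length, we can factor the inclusion $\Omega^t\to\Omega$, up to homotopy, through a manifold of dimension at most $C(t+1)$. So $\alpha>0$. Continuity follows from $F_\kappa\le e^{C|\kappa-\kappa'|}F_{\kappa'}$, and evenness from $\ell_{-\kappa}(rx)=\ell_\kappa(x)$.
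\end{proof}

\subsection{Varying the metric}
For $y\in H_d(\Lambda)$, let $y[\kappa]$ denote a cycle in $\Lambda_\kappa^{\alpha(\kappa)d+C}\times\{\kappa\}$ that represents $y$. Its class is unique up to $\approx$. If $\chi$ is a continuous function on a compact interval $I'\subset I$, put $X(\chi)=\{(x,\kappa):\kappa\in I',\ \ell_\kappa(x)<\chi(\kappa)\}$.

\begin{lem}\label{lem:family}\
\begin{itemize}
\item[(a)] Every class in $H_d(X(\chi))$ becomes in $X(\chi+C)$ a sum of classes $y_i[\kappa_i]$ with $\alpha(\kappa_i)d\le\chi(\kappa_i)+C$.
\item[(b)] If $y\in H_d(\Lambda)$ and $I'=[\kappa,\kappa']$, there is a chain $y[\kappa,\kappa']$ in $X(d\alpha+C)$ with boundary $y[\kappa]+y[\kappa']$.
\item[(c)] Let $\chi=a\alpha$ on $I'$, with $a>0$. Consider a homology class of $X(\chi)$, of any degree, relative to the two end fibers. If both components of its boundary vanish in $H_*(\Lambda)$, then it vanishes when $\chi$ is replaced by $\chi+C$.
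\item[(d)] Let $J$ be a component of $\{\alpha<s\}$, let $\xi\in H^d(\Lambda)$ and $t\le sd-C$. There is $\xi^J\in H^d(X(t))$ whose restriction to the fiber over $\kappa$ is $\xi$ if $\kappa\in J$, and is $0$ otherwise.
\end{itemize}
\end{lem}
\begin{proof}
Cover $I'$ by intervals, of which only consecutive ones overlap. We take them so short that, on each of them, the levels involved and the lengths of the loops below these levels vary by less than $1$. The number of intervals will play no role.

(a) Use the Mayer--Vietoris sequence for the unions of the even and of the odd intervals. The connecting map vanishes for $\Lambda\times I'$. So it sends our class to classes over the overlaps that vanish in $H_*(\Lambda)$, and these are negligible by Proposition~\ref{prop:mean}. After a bounded increase of the level, our class is therefore a sum of classes lying in single fibers. Apply Proposition~\ref{prop:mean} to each of them.

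(b) Join the representatives of $y$ over consecutive intervals, using Proposition~\ref{prop:mean}(c).

(c) The boundary is negligible, so we may assume that the class is absolute, of some degree $d$. By (a) it is a sum of classes $y_i[\kappa_i]$ with $d\le a+C$. By (b) these can be moved to an end fiber within $X(\chi+C)$.

(d) At a boundary point of $J$ in $I$ we have $\alpha=s$, so $\xi$ vanishes on the part of $X(t)$ over a neighborhood of that point. Glue $\xi$ and $0$ by Mayer--Vietoris.
\end{proof}

By (a), two cohomology classes of $X(t+C)$ with the same restrictions to the fibers agree on $X(t)$. We always take $\xi^J$ to be restricted from such a higher level, which makes it unique.

\section{On the double iterates}\label{sec:double}

\subsection{Equivariant homology}
Let $R=\F[u]$, with $u$ of homological degree $-1$. For a space $E$ with an involution $\sigma$, let $\bC(E)=C_*(E)\otimes R$, with differential $\partial+u(1+\sigma)$, and let $\bH(E)$ be its homology. The cohomology of $\mathrm{Hom}_R(\bC(E),R)$ is the Borel cohomology $H^*_\sigma(E)$. We recall some standard facts (compare \cite{AP}), which hold for pairs as well.
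\begin{itemize}
\item[(E1)] Setting $u=0$ gives the \emph{reduction} $\bH(E)\to H_*(E)$, with kernel $u\bH(E)$. The same holds in cohomology.
\item[(E2)] $u^{-1}\bH(E)=H_*(E^\sigma)[u,u^{-1}]$, because $\sigma$ permutes freely the singular simplices not contained in $E^\sigma$. The image of a class in this group is its \emph{localization}. It vanishes exactly when the class is torsion.
\item[(E3)] If $E=O\sqcup\sigma O$ with $O$ open, then $u\bH(E)=0$. By Mayer--Vietoris, if $E$ is covered by $k$ open sets of this form, then $u^k\bH(E)=0$.
\item[(E4)] If $E$ has the $\sigma$-homotopy type of a finite dimensional manifold, then $\bH(E)$ vanishes in large degrees. In particular, its quotient by the torsion is free.
\item[(E5)] Let $\sigma$ exchange the factors of $E\times E$, and let $E'\subset E$ be any subset, possibly empty. Then $u^2$ kills the torsion of $\bH(E\times E,E'\times E')$.
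\end{itemize}
For (E5), Steenrod's computation \cite{SE}, applied to finite complexes and followed by a direct limit, identifies $\bH(E\times E)$ naturally with the homology of $H_*(E)\otimes H_*(E)\otimes R$ for the differential $u(1+\sigma)$. Choosing bases adapted to $H_*(E')\to H_*(E)$, we see that the kernel and the cokernel of $\bH(E'\times E')\to\bH(E\times E)$ are sums of copies of $R$ and $R/u$.

Suppose now that $\sigma$ is the half-turn of a circle action. Let $\Delta:H_d\to H_{d+1}$ be the operator given by the action. For a cycle $z$, let $\Gamma z$ be the chain swept out by $z$ during a half-turn. Then $(1+\sigma)\Gamma z$ represents $\Delta[z]$, and in $\bC(E)$
\begin{equation}\label{eq:sharp}
z^\sharp=z+u\,\Gamma z\qquad\text{has boundary}\qquad u^2(1+\sigma)\Gamma z .
\end{equation}

\subsection{A basis of the loop homology}
Put $a_j=j(n-1)$. Concatenating $j$ loops of $\Sigma$ and rotating the result gives a map $\mathcal T_j=S^1\times_{\Z/j}\Sigma^j\to\Lambda$, familiar from \cite{CC}. Let $h_j\in H_{a_j+1}(\Lambda)$ be the image of the fundamental class. The map $S^1\times\Sigma^j\to\mathcal T_j$ has degree $j$, so
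\begin{equation}\label{eq:Delta}
\Delta U^j=j\,h_j .
\end{equation}
The Wang boundary map of $\Lambda$ vanishes, since $\F[U]$ is commutative. Thus $H_*(\Omega)$ injects into $H_*(\Lambda)$, and intersection with a fiber identifies the cokernel with $H_{*-n}(\Omega)$. In $S^n$, a point other than the base point is met exactly once by exactly one loop of $\Sigma$, so the intersection of $h_j$ with a fiber is $U^{j-1}$. It follows that $1$ and the classes $U^j,h_j$, $j\ge1$, form a basis of $H_*(\Lambda)$.

Of the two classes $U^j$ and $h_j$, call $v_j$ the one of degree $\equiv n-1$, and $e_j$ the one of degree $\equiv n \pmod 2$. For odd $j$ we have $v_j=U^j$ and $e_j=h_j$. Let $\xi_j\in H^*(\Lambda)$ be the element of the dual basis that corresponds to $v_j$. We write $\doteq$ for equality up to a power of $u$.

\begin{lem}\label{lem:basis}
There are classes $\be_j\in\bH(\Lambda)$ and $\bxi_j\in H^*_\sigma(\Lambda)$, with reductions $e_j$ and $\xi_j$, such that the localization of $\be_j$ and the restriction of $\bxi_j$ to $\Lambda^\sigma$ are $\doteq e_{j/2}$ and $\doteq\xi_{j/2}$ for even $j$, and vanish for odd $j$.
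\end{lem}
\begin{proof}
The closed $\sigma$-manifolds $\Sigma^{2i}$ and $\mathcal T_{2i}$ map equivariantly to $\Lambda$, and their fixed sets are $\Sigma^i$ and $\mathcal T_i$. By the integration formula \cite{AP}, the fundamental class of a closed $\sigma$-manifold $E$ localizes to $\sum_ku^{-\operatorname{rank}\nu-k}\,\bar w_k(\nu)\cap[E^\sigma]$. Here $\nu$ is the normal bundle of $E^\sigma$ and $\bar w$ is the inverse of the total Stiefel--Whitney class.

For $\Sigma^i$ the bundle $\nu$ is stably trivial. The manifold $\mathcal T_i$ is a mapping torus with fiber $\Sigma^i$, and the monodromy of $\nu$ is $(\zeta_1,\dots,\zeta_i)\mapsto(\zeta_2,\dots,\zeta_i,-\zeta_1)$. Let $L$ be the flat bundle with fiber $\R^i$ and this monodromy, whose determinant is $(-1)^i$. Since $T\Sigma\oplus\R=\R^n$, we have $\nu\oplus L\cong nL$. Hence the two fundamental classes localize as follows:
\[[\Sigma^{2i}]\mapsto u^{-a_i}U^i,\qquad [\mathcal T_{2i}]\mapsto u^{-a_i}h_i+a_i\,u^{-a_i-1}U^i .\]
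If $a_i$ is even, let $\bv_{2i}$ and $\be_{2i}$ be these two classes, in the appropriate order. If $a_i$ is odd, then $n$ is even, $i$ is odd, $e_{2i}=U^{2i}$ and $e_i=h_i$. In this case put $\bv_{2i}=[\mathcal T_{2i}]$ and $\be_{2i}=[\Sigma^{2i}]+u[\mathcal T_{2i}]$. In both cases the localization of $\be_{2i}$ is $\doteq e_i$, and that of $\bv_{2i}$ is $\doteq v_i$ modulo multiples of $e_i$.

For odd $j$, let $z_j$ represent $U^j$ and put $\bv_j=z_j^\sharp$, $\be_j=(1+\sigma)\Gamma z_j$. By \eqref{eq:sharp} the boundary of $\bv_j$ is $u^2\be_j$. A constant loop and all the $\bv_j,\be_j$ define a map from a free complex to $\bC(\Lambda)$. It is a quasi-isomorphism modulo $u$, and also after inverting $u$. As $R$ is a graded principal ideal domain, it is a homotopy equivalence. Let $\bxi_j$ correspond to the cocycle that takes the coefficient of $\bv_j$.
\end{proof}

\subsection{A bound on the torsion}
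For a filtered complex $\cC$, let $\cC[t]$ stand for either $\cC^t$ or $\cC/\cC^t$; the two cases are treated simultaneously. We use the same notation for filtered spaces.

\begin{lem}\label{lem:torsion}
There is an integer $k_0$, independent of $\kappa$ and $t$, such that $u^{k_0}y$ is negligible for every torsion class $y\in\bH(\Lambda[t])$.
\end{lem}
\begin{proof}
The set $(\Omega\times\Omega)^t$ is covered by its subset $\Omega^{t/2}\times\Omega^{t/2}$ and by the open set where the two loops have different lengths. By (E3) and (E5), $u^3$ kills the torsion of $\bH((\Omega\times\Omega)[t])$.

Consider the loops for which $x(0)$ and $x(\frac12)$ are close. They form a neighborhood of $\cF$, which is deformed into $\cF$, boundedly and equivariantly, by inserting short segments that lead to the midpoint of these two points. On the other hand, embed $S$ in some $\R^k$. The signs of the coordinates of $x(0)-x(\frac12)$ give a cover of $\Lambda\setminus\cF$ as in (E3). By excision, a fixed power of $u$ makes every class in $\bH\big((C_*(\Lambda)/C_*(\cF))[t]\big)$ negligible.

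In what follows we may increase $t$ by a bounded amount and multiply $y$ by a fixed power of $u$. By the preceding paragraph $y$ comes from a class $y_1\in\bH(\cF[t])$. It is torsion, since $\cF$ contains $\Lambda^\sigma$. By case (iv) of Lemma~\ref{lem:wang} and the first paragraph, $y_1$ comes from a class $y_2\in\bH((\Omega\times\Omega)[t])$. It remains to show that $y_2$ becomes torsion.

The coefficients of its localization lie in the kernel of $H_*(\Omega[t/2])\to H_*(\Lambda[t/2])$. This kernel is negligible, by Proposition~\ref{prop:mean} and the injectivity of $H_*(\Omega)\to H_*(\Lambda)$. For sublevels this is immediate. A relative class of degree $d$ in the kernel comes, after a bounded increase of $t$, from $H_d(\Omega)$, and its image in $H_d(\Lambda)$ comes from $\Lambda^{t/2}$. Either this image is zero, or $t/2\ge\alpha(\kappa) d-C$; in the latter case Proposition~\ref{prop:mean}(b) applies after another bounded increase.
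\end{proof}

\begin{prop}\label{prop:lifts}\
\begin{itemize}
\item[(a)] If $t\le\alpha(\kappa)a_j-C$, then $\bxi_j$ vanishes on $\Lambda_\kappa^t$.
\item[(b)] If $t\ge\alpha(\kappa)a_j+C$, then $\be_j$ comes from $\bH(\Lambda_\kappa^t)$, and any two of its preimages agree in $\bH(\Lambda_\kappa^{t+C})$.
\end{itemize}
\end{prop}
\begin{proof}
(b) Let $y\in\bH(\Lambda,\Lambda^t)$ have degree at most $a_j+2$. Apply Proposition~\ref{prop:mean}(b) and (E1) $k_0$ times. After a bounded increase of $t$ we get $y=u^{k_0}y'$. If $y$ is torsion, so is $y'$, and $y$ is negligible by Lemma~\ref{lem:torsion}.

The image of $\be_j$ in $\bH(\Lambda,\Lambda^t)$ is torsion, because its localization is zero or is given by $e_{j/2}$, which comes from $\Lambda^{t/2}$. This proves existence. Two preimages differ by the boundary of some $y\in\bH(\Lambda,\Lambda^t)$. By Proposition~\ref{prop:mean}(c) applied to the fixed set, this boundary becomes torsion after a bounded increase of $t$. As above, it also becomes divisible by $u^{k_0}$. So it is negligible, by Lemma~\ref{lem:torsion}.

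(a) By Proposition~\ref{prop:mean}(a) and (E1), for a suitable $C$ we have $\bxi_j=u^{k_0}\zeta$ on $\Lambda^t$, and $\bxi_j$ vanishes on the fixed set $\Lambda^{t/2}$. By (E2), $\zeta$ then vanishes as a functional on $\bH(\Lambda^t)$. By the universal coefficient theorem and (E4), $\zeta$ belongs to $\mathrm{Ext}^1_R(\mathrm{Tors}\,\bH(\Lambda^t),R)$. By Lemma~\ref{lem:torsion}, $u^{k_0}\zeta$ vanishes on $\Lambda^{t-C}$.
\end{proof}

\section{On the case of finitely many towers of iterates}\label{sec:towers}

\subsection{The homology of the sublevels}
The functional $f$ satisfies the Palais--Smale condition (see Subsection~\ref{sub:reduction}). Consider the following assumptions.
\begin{itemize}
\item[(A1)] There are prime loops $x_1,\dots,x_q$ such that the nonconstant critical points of $f$ form the pairwise distinct circles $S^1\cdot x_i^k$ and $S^1\cdot rx_i^k$, $k\ge1$. We put $l_i=\sqrt{f(x_i)}$.
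\item[(A2)] There are numbers $\bar\mu_i\ge0$ such that $H_d\big(Z(kl_i)\cup S^1\cdot x_i^k,\,Z(kl_i)\big)$ has dimension at most $C$, and vanishes if $|d-k\bar\mu_i|>C$.
\end{itemize}

\begin{teo}\label{thm:abstract}
If $S$ is a homotopy sphere, then {\rm(A1)} and {\rm(A2)} cannot both hold.
\end{teo}

We assume them throughout this section and derive a contradiction. A \emph{stage of level $t$} is the union $Z$ of $Z(t)$ with some, possibly none, of the critical circles on which $\sqrt f=t$. Its fixed set $Z^\sigma$ is a stage of level $t/2$. By the equivariant deformation lemmas \cite[Chapter~I]{Cha}, for small $\varepsilon>0$ the largest stage of level $t$ is equivariantly homotopy equivalent to $Z(t+\varepsilon)$, and $Z(t-\varepsilon)\subset Z(t)$ is a homology equivalence. For any stage, $\bH(Z,Z(t))$ is thus a direct summand of $\bH(Z(t+\varepsilon),Z(t))$. So $\bH(Z)$ vanishes in large degrees. Also $H_*(Z)$ is finite dimensional, since $Z(\varepsilon)\simeq S$.

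Let $s_1<\dots<s_m$ be the numbers $l_i/\bar\mu_i$ with $\bar\mu_i>0$, together with $\alpha(0)$. Put $s_0=0$ and $s_{m+1}=\infty$.

\begin{lem}\label{lem:structure}\
\begin{itemize}
\item[(a)] The set $\Pi_i$ of components of $\{\alpha<s\}$ is finite and independent of $s\in\left]s_i,s_{i+1}\right[$. Each $J\in\Pi_i$ contains a point $\kappa_J$ with $\alpha(\kappa_J)\le s_i$. In particular, $\Pi_0=\emptyset$.
\item[(b)] Let $d\ge C$ and $s_id+C\le t\le s_{i+1}d-C$. For every stage $Z$ of level $t$, the map $y\otimes J\mapsto y[\kappa_J]$ is an isomorphism $H_d(\Lambda)\otimes\F^{\Pi_i}\to H_d(Z)$.
\item[(c)] $\dim H_d(Z)\le C$ for all $d$ and all stages $Z$.
\end{itemize}
\end{lem}
\begin{proof}
By (A2), the group $H_d(Z)$ does not change as $Z$ runs through the stages considered in (b). Call it $H$. Fix $s_i<s<s'<s_{i+1}$ and let $d$ be large. Lemma~\ref{lem:family}(a), at a level between $s_id$ and $sd$, shows that the classes $y[\kappa]$ with $\alpha(\kappa)<s$ generate $H$. A sum of such classes vanishes if and only if the corresponding element of $H_d(\Lambda)\otimes H_0(\{\alpha<s'\})$ does. For one implication use Lemma~\ref{lem:family}(b) at a level between $s'd$ and $s_{i+1}d$. For the other use Lemma~\ref{lem:family}(d) at a level between $sd$ and $s'd$. Thus
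\[H\cong H_d(\Lambda)\otimes\operatorname{Im}\big[H_0(\{\alpha<s\})\to H_0(\{\alpha<s'\})\big].\]
So the rank of the map in brackets is finite and independent of $s$ and $s'$. Since $\{\alpha<s'\}$ is the increasing union of the sets $\{\alpha<s\}$, these maps are isomorphisms. Taking for $\kappa_J$ a minimum point of $\alpha$ on $J$, we obtain (a) and (b).

An interval of levels of bounded length contains a bounded number of critical circles. For $d\ge C$, (c) therefore follows from (b). For $d<C$ and large $t$, the kernel of $H_d(Z)\to H_d(Z(t+C))$ has bounded dimension for the same reason. Its image has dimension at most $\dim H_d(\Lambda)$, by Lemma~\ref{lem:family}(a),(b).
\end{proof}

\subsection{A corrected Betti number}
Fix $0<\delta<\frac1{10}$ with $(1+5\delta)s_i<(1-5\delta)s_{i+1}$ for all $i$. Let $T=2^N$, with $N$ so large that $\delta T$ is much greater than the constants $C$. Put
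\[A=Z\big((1-3\delta)T\big),\qquad W=Z\big((1+3\delta)T\big).\]
An integer $j\ge1$ is \emph{active of type $i$} if $|s_ia_j-T|\le2\delta T$. If $j$ is not active, there is a unique $i$ with
\begin{equation}\label{eq:inactive}
s_ia_j<(1-2\delta)T,\qquad s_{i+1}a_j>(1+2\delta)T,
\end{equation}
and we put $p_j=|\Pi_i|$. Let $P_N$ be the sum of these numbers $p_j$; it is finite because $\Pi_0=\emptyset$. Note that $2j$ plays for $N$ exactly the role that $j$ plays for $N-1$.

We define two finite families, indexed by the active integers. For $j$ active of type $i$:
\begin{itemize}
\item $\cV$ contains the classes $\xi_j^J\in H^*(W)$, for all $J\in\Pi_i$;
\item $\cD$ contains the classes $e_j[\kappa_J,\kappa_{J'}]\in H_*(W,A)$, for all consecutive $J,J'\in\Pi_{i-1}$ that lie in the same member of $\Pi_i$.
\end{itemize}
The first classes exist by Lemma~\ref{lem:family}(d), with $s=s_i(1+4\delta)/(1-2\delta)$. The second ones exist because $\alpha\le s_i$ on $[\kappa_J,\kappa_{J'}]$ and $s_{i-1}a_j<(1-5\delta)T$. They are independent of choices by Lemma~\ref{lem:family}(c).

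Choose representing cocycles and chains. The cocycles define a map $V:C_*(W)\to\F^{\cV}$. For $\eta\in\F^{\cD}$, let $D\eta\in C_*(W)$ be the corresponding combination of the chains. If $Z$ is a stage whose level $t$ satisfies $|t-T|<\delta T$, form the complex
\begin{equation}\label{eq:Y}
\begin{gathered}
Y(Z)=C_*(Z)\oplus\F^{\cD}\oplus\F^{\cV},\\
\partial(c,\eta,\nu)=\big(\partial(c+D\eta),\,0,\,V(c+D\eta)\big).
\end{gathered}
\end{equation}
Let $\rk_N(Z)$ be the sum of the following two numbers:
\begin{itemize}
\item the rank of the family $\partial\cD$ in $H_*(Z)$;
\item the rank of $V$ on the space of those $y\in H_*(W)$ whose image in $H_*(W,Z)$ lies in the span of $\cD$.
\end{itemize}
The complex \eqref{eq:Y} is built by two mapping cones, and their exact sequences give
\begin{equation}\label{eq:dimY}
\dim H_*(Y(Z))=\dim H_*(Z)+|\cD|+|\cV|-2\rk_N(Z).
\end{equation}
Finally, set
\[B_N(Z)=\dim H_*(Z)-2\rk_N(Z)-2P_N .\]

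\begin{lem}\label{lem:bounded}
$B_N(Z)\le C$, with $C$ independent of $N$ and $Z$.
\end{lem}
\begin{proof}
Call $j$ \emph{good} if Lemma~\ref{lem:structure}(b) applies to $Z$ in both degrees $a_j$ and $a_j+1$, with the same index $i=i(j)$. The number of integers that are not good is bounded, and so is the number of degrees in which that statement does not apply. By Lemma~\ref{lem:structure},
\[\dim H_*(Z)\le2\sum_{j\ \mathrm{good}}|\Pi_{i(j)}|+C .\]
If a good $j$ is not active, then $|\Pi_{i(j)}|=p_j$. If it is active of type $i$, then $i(j)$ is $i$ or $i-1$. In the first case the classes $v_j[\kappa_J]\in H_*(Z)$, $J\in\Pi_i$, contribute $|\Pi_i|$ to the rank of $V$. In the second case, let $k$ be the number of members of $\Pi_i$ that contain a member of $\Pi_{i-1}$. The classes $v_j[\kappa_J]$, $J\in\Pi_{i-1}$, contribute $k$ to the rank of $V$, and the members of $\partial\cD$ with index $j$ have rank $|\Pi_{i-1}|-k$. The contributions of different $j$ are independent. So $\rk_N(Z)+P_N\ge\sum_{j\ \mathrm{good}}|\Pi_{i(j)}|$.
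\end{proof}

\begin{prop}[Doubling inequality]\label{prop:doubling}
For large $N$, $B_N(Z)\ge B_{N-1}(Z^\sigma)$.
\end{prop}
\begin{proof}
We first lift $\cV$ and $\cD$. By Proposition~\ref{prop:lifts}(a), the gluing in Lemma~\ref{lem:family}(d) can be performed with $\bxi_j$. This gives classes $\bxi_j^J\in H^*_\sigma(W)$. The reduction of $\bxi_j^J$ is $\xi_j^J$, and its restriction to $W^\sigma$ is $\doteq\xi_{j/2}^J$ for even $j$ and zero for odd $j$. Indeed, these statements can be checked on the fibers, by the remark after Lemma~\ref{lem:family}.

By Proposition~\ref{prop:lifts}(b), the construction in Lemma~\ref{lem:family}(b) can be performed with $\be_j$. It gives a chain in $\bC(X(a_j\alpha+C))$ over $[\kappa_J,\kappa_{J'}]$, whose boundary consists of two cycles in the end fibers that represent $\be_j$. By Lemma~\ref{lem:family}(c), its reduction in $H_*(W,A)$ is $e_j[\kappa_J,\kappa_{J'}]$. Applying the same statement to each coefficient, we see that its localization in $H_*(W^\sigma,A^\sigma)[u,u^{-1}]$ is $\doteq e_{j/2}[\kappa_J,\kappa_{J'}]$ for even $j$ and zero for odd $j$.

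With these lifts, formula \eqref{eq:Y} defines a complex $\bY=\bC(Z)\oplus R^{\cD}\oplus R^{\cV}$ of free graded $R$-modules; we write $\mathbf V$ for the lift of $V$. Modulo $u$ this complex is $Y(Z)$, for some choice of representatives. Its homology vanishes in large degrees and is finite dimensional modulo $u$, so it is finitely generated. After inverting $u$, the lifts become the families $\cV$ and $\cD$ for $N-1$, up to units and with some zero members added. Formula \eqref{eq:dimY} over $\F[u,u^{-1}]$ shows that $H_*(\bY)$ has rank
\[\dim H_*(Z^\sigma)+|\cD|+|\cV|-2\rk_{N-1}(Z^\sigma).\]
If $k$ is the number of its cyclic torsion summands, then $\dim H_*(Y(Z))$ exceeds this rank by $2k$. Hence
\[B_N(Z)-B_{N-1}(Z^\sigma)=2k-2(P_N-P_{N-1}),\]
and $P_N-P_{N-1}$ is the sum of the $p_j$ over the odd integers $j$ that are not active.

Take such a $j$, let $i$ be as in \eqref{eq:inactive}, and let $J\in\Pi_i$. The class $U^j[\kappa_J]$ is represented by a cycle $z$ in $Z$. The component of $\mathbf V(z^\sharp)$ given by $\bxi_{j'}^{J'}$ is a scalar multiple of $u^{\deg\xi_{j'}-a_j}$. This exponent is even, and the constant term vanishes because $j'\ne j$. So $u^2$ divides $\mathbf V(z^\sharp)$. By \eqref{eq:sharp},
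\[\big((1+\sigma)\Gamma z,\ 0,\ u^{-2}\mathbf V(z^\sharp)\big)\]
is a cycle of $\bY$ whose class is killed by $u^2$.

The reductions of these classes, for all such $j$ and $J$, are linearly independent in $H_*(Y(Z))$. Indeed, their first components represent $h_j[\kappa_J]$, by \eqref{eq:Delta}. Let $h_j^*$ be dual to $h_j$. By \eqref{eq:inactive} and Lemma~\ref{lem:family}(d), the classes $(h_j^*)^J$ are defined on $Z$. They are dual to the classes $h_j[\kappa_J]$, and they vanish on $\partial\cD$. Therefore $k\ge P_N-P_{N-1}$.
\end{proof}

\subsection{The two orientations}
Below, \emph{free} means free over the group ring of $\langle r\rangle$.

\begin{prop}\label{prop:free}
There are arbitrarily long intervals of levels with the following property. If $t$ is a critical level in the interval, and $Z_-\subset Z_+$ are the smallest and the largest stage of level $t$, then the kernel of $H_d(Z_-)\to H_d(Z_+)$ is free for all $d\equiv n-1\pmod2$.
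\end{prop}
\begin{proof}
Let $b$ be the maximum of the integers $B_N(Z(t))$, over all sufficiently large $N$ and all regular levels $t$ with $|t-2^N|<\delta2^N$. It exists by Lemma~\ref{lem:bounded}. For some $N_1$ it is attained on an interval $[t_1,t_2]$ of regular levels. By Proposition~\ref{prop:doubling}, for $N>N_1$ every stage with level in $2^{N-N_1}[t_1,t_2]$ satisfies $B_N\ge b$, and equality holds at the regular levels.

Let $t$ be a critical level in the interior of this interval. Then $B_N(Z_\pm)=b$. Let $Z'$ be the stage of level $t$ obtained by attaching only the circles $S^1\cdot x_i^k$, and let $Z''=rZ'$. They form an open cover of $Z_+$ with intersection $Z_-$, so there is a long exact sequence
\[\cdots\to H_*(Y(Z_-))\to H_*(Y(Z'))\oplus H_*(Y(Z''))\to H_*(Y(Z_+))\to\cdots\]
Since $B_N(Z')\ge b$ and $B_N(Z'')\ge b$, the total dimension of the middle term is at least the sum of the other two. Hence the first map is injective.

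Let $d\equiv n-1$, and let $K',K''\subset H_d(Z_-)$ be the kernels of the maps to $H_d(Z')$ and $H_d(Z'')$. Suppose that a cycle $y$ represents a class in $K'\cap K''$. The members of $\cV$ have degree $\equiv n-1$, so they vanish on chains of degree $d+1$. Thus $(y,0,0)$ bounds in $Y(Z')$ and in $Y(Z'')$, hence in $Y(Z_-)$. The members of $\partial\cD$ have degree $\equiv n$, so $y$ bounds in $Z_-$. Therefore $K'\cap K''=0$.

Finally, $H_*(Z_+,Z_-)=H_*(Z',Z_-)\oplus H_*(Z'',Z_-)$, so the kernel in the statement is $K'\oplus K''=K'\oplus rK'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Let $\alpha(0)=s_i$. Choose a very long interval as in Proposition~\ref{prop:free}, and an odd $j$ such that $s_ia$ is within a bounded distance of its midpoint, where $a=a_j$. Note that $a\equiv n-1$. The interval contains regular levels $t'<s_ia<t''$ such that:
\begin{itemize}
\item $H_a(Z(t'))$ and $H_{a-1}(Z(t'))$ are free;
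\item $U^j[0]$ defines an $r$-invariant class in $H_a(Z(t''))$.
\end{itemize}
The first property follows from Lemma~\ref{lem:structure}(b), because no member of $\Pi_{i-1}$ contains $0$, so that $r$ permutes them freely. The second follows from Proposition~\ref{prop:mean}(c), as $rU^j=U^j$ in $\Lambda$.

Put $\rho=1+r$. For a bounded complex $\cC$ with an action of $r$, let $\Theta(\cC)$ be the homology of $\bigoplus_d\cC_d$ with differential $\partial+\rho$. This is Tate homology. It takes short exact sequences to exact triangles, and it vanishes when all homology groups of $\cC$ are free. Let $C_{\le d}(Z)$ be the truncated complex
\[C_d(Z)/\partial C_{d+1}(Z)\to C_{d-1}(Z)\to\cdots\to C_0(Z).\]
At a critical level between $t'$ and $t''$, the cone of $C_{\le d}(Z_-)\to C_{\le d}(Z_+)$ has homology $H_*(Z_+,Z_-)$ in degrees $\le d$, which is free. In degree $d+1$ its homology is the kernel considered in Proposition~\ref{prop:free}. So, for $d=a$ and $d=a-2$, inclusion induces an isomorphism
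\[\Theta\big(C_{\le d}(Z(t'))\big)\cong\Theta\big(C_{\le d}(Z(t''))\big).\]
The map $\Theta(C_{\le a})\to\Theta(C_{\le a-2})$ is an isomorphism for $Z(t')$, by the choice of $t'$. Hence it is one for $Z=Z(t'')$. This means that $\Theta$ vanishes on the two-term complex
\[C_a(Z)/\partial C_{a+1}(Z)\longrightarrow\{\text{cycles of degree $a-1$ in $Z$}\}.\]
In other words, every $r$-invariant class in $H_a(Z)$ is represented by a cycle $\rho y$, where $\partial y=\rho z$ for some cycle $z$.

Write $U^j[0]$ in this form. The two arcs from $0$ to $\frac12$ form a reflection invariant fundamental cycle of $\R/\Z$. Using it, we realize $\Delta$ by a chain map that commutes with $r$. Since $\rho\Delta z=\partial\Delta y$, the class of $\Delta z$ in $H_a(Z)$ is invariant. So $\Delta z=\rho y'+\partial w$ for some chains $y'$ and $w$. Then $\Delta y+\rho w$ is a cycle, and
\[\Delta(\rho y)=\rho(\Delta y+\rho w).\]
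Passing to $\Lambda$ and using \eqref{eq:Delta}, we get $h_j\in\rho H_{a+1}(\Lambda)$. But $H_{a+1}(\Lambda)$ is spanned by $h_j=\Delta U^j$ and, if $n=2$, by $U^{j+1}$. These classes are $r$-invariant, so $\rho H_{a+1}(\Lambda)=0$. This is a contradiction.
\end{proof}

\section{Closed geodesics in stationary spacetimes}\label{sec:lorentz}

\subsection{Reduction to the Cauchy surface}\label{sub:reduction}
Let $(M,\mathfrak g)$ be a connected spatially compact stationary spacetime of dimension $n+1\ge3$. We may take $S$ smooth and spacelike. The flow of $\mathcal K$ identifies $M$ with $\R\times S$, with $\mathcal K=\partial_\theta$ (see \cite{CFS}). Completing the square, we can write
\[\mathfrak g=|\cdot|^2-\beta\,(\mathrm d\theta-\omega)^2\]
for data as in Subsection~\ref{sub:setup}. Condition (c) there says that $S$ is spacelike.

Each $x\in\Lambda$ lifts to a closed curve $\gamma=(\theta,x)$ on which $\mathfrak g(\dot\gamma,\mathcal K)$ is a constant $\lambda$, and the lift is unique up to the flow of $\mathcal K$. Indeed, $\dot\theta=\omega(\dot x)-\lambda/\beta$ has mean zero exactly when $\lambda$ is the minimum point in \eqref{eq:f}. Moreover $\int\mathfrak g(\dot\gamma,\dot\gamma)=f(x)$. Thus, up to a factor $2$, $f$ is the constrained action functional of \cite{BMP,JLP}. We use the following results from those papers.
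\begin{itemize}
\item The functional $f$ is smooth and satisfies the Palais--Smale condition. Its nonconstant critical points correspond to the closed geodesics of $M$, modulo the flow of $\mathcal K$. It has a minimum on each component of $\Lambda$ \cite{BMP}.
\item Suppose that the critical orbits of all iterates $x^k$ of a critical point are isolated. Then, over any field, their local homology has uniformly bounded dimension, and it is concentrated in degrees within a bounded distance of the Morse index $\mu(x^k)$ \cite{BMP}.
\item Up to a term in $\{0,1\}$, $\mu(x^k)$ is the sum over the $k$-th roots of unity of a nonnegative step function on the circle \cite[Theorem~5.1]{JLP}. Hence $\mu(x^k)-k\bar\mu$ is bounded, where $\bar\mu$ is the mean of that function.
\end{itemize}
Two closed geodesics with the same image are iterates of one prime geodesic, up to rotation and reversal. No reflection of the parameter preserves a nonconstant critical point, since the velocity of the geodesic would vanish at a fixed point of the reflection. Consequently, \emph{if $M$ has only finitely many geometrically distinct closed geodesics, then {\rm(A1)} and {\rm(A2)} hold.}

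A finite cover of $M$ is again a spatially compact stationary spacetime, and each closed geodesic of $M$ is covered by finitely many prime closed geodesics. So we may pass to finite covers when proving that there are infinitely many.

\subsection{Infinite cyclic fundamental group}
The next argument follows Bangert and Hingston \cite{BH}. The one new point is that the test families are built with $\kappa$ frozen.

\begin{prop}\label{prop:BH}
If $\pi_1(S)=\Z$, then $M$ has infinitely many geometrically distinct closed geodesics.
\end{prop}
\begin{proof}
Suppose not. Since $n\ge2$, $S$ is not homotopy equivalent to a circle. Let $k\ge2$ be minimal with $\pi_k(S)\ne0$, and let $\mathfrak t$ generate $\pi_1(S)$. By the Hurewicz theorem, $\pi_k(S)$ is a finitely generated module over the Noetherian ring $\Z[\mathfrak t^{\pm1}]$. So it has a simple quotient. This is a finite field, on which $\mathfrak t$ acts with some finite order $\nu_0$. Choose $a\in\pi_k(S)$ with nonzero image in it.

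Let $w_i\in\Z$ be the class of the prime critical point $x_i$. Not all $w_i$ vanish, since $f$ has a minimum on each component. Among those $x_i$ with $w_i\ne0$, choose one that minimizes $l_i/|w_i|$, and denote its data by $x,l,w$. On the component of $\Lambda$ that contains $x^\nu$, the critical values of $\sqrt f$ are among the numbers $\nu|w|l_i/|w_i|$. So the minimum is $\nu l$, and every other critical value is at least $\nu(l+\varepsilon)$, with $\varepsilon>0$ independent of $\nu$.

Represent $a$ by a family of loops $a(z)$, $z\in S^{k-1}$, based at $x(0)$. By Lemma~\ref{lem:models} there is $\kappa$ with $\ell_\kappa(x)\le l$. The family $(a(z)x^\nu,\kappa)$ lies in $X(\nu l+C)$, with $C$ independent of $\nu$. By the same lemma, the map $z\mapsto a(z)x^\nu$ is homotopic to a map into $Z(\nu l+C)$. For large $\nu$ it is therefore homotopic to a map into a circle of minima.

Such a map is null-homotopic. This is clear for $k\ge3$. For $k=2$, evaluation at $0$ embeds the fundamental group of that circle in $\pi_1(S)$, and it is constant on our family. In the homotopy sequence of $\Omega\to\Lambda\to S$ at $x^\nu$, the boundary map $\pi_k(S)\to\pi_{k-1}(\Omega)=\pi_k(S)$ has image $(1-\mathfrak t^{\nu w})\pi_k(S)$. So $a$ lies in this submodule for all large $\nu$. This is false when $\nu_0$ divides $\nu$.
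\end{proof}

\subsection{The multiplicity theorem}

\begin{teo}\label{thm:main}
Let $(M,\mathfrak g)$ be a connected Lorentzian manifold of dimension at least three, with a complete timelike Killing vector field and a compact Cauchy surface $S$. Then $M$ has infinitely many geometrically distinct closed geodesics in each of the following cases:
\begin{enumerate}
\item the universal cover of $S$ is a homotopy sphere of dimension $\dim S$;
\item $\pi_1(S)$ is infinite abelian or, more generally, it is residually finite and has a subgroup of finite index that maps onto $\Z$;
\item $\dim M=3$ or $\dim M=4$.
\end{enumerate}
\end{teo}
\begin{proof}
In case (1), pass to the universal cover, which is finite, and apply Theorem~\ref{thm:abstract}.

In case (2) we may assume that $G=\pi_1(S)$ itself maps onto $\Z$. If this map is injective, use Proposition~\ref{prop:BH}. Otherwise choose $g\ne1$ in its kernel, and a finite quotient $G'$ of $G$ in which $g$ has image $g'\ne1$. The elements $(|G'|,1)$ and $(0,g')$ lie in the image of $G$ in $\Z\times G'$, and they generate a subgroup of finite index. After passing to a finite cover, $G$ therefore maps onto $\Z\times\Z/p$ for some prime $p$. None of the elements $(p^k,1)$ of this group is a proper multiple. Minimizing $f$ in free homotopy classes over them gives infinitely many geometrically distinct prime closed geodesics.

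In case (3), if $\pi_1(S)$ is finite then (1) applies. An infinite fundamental group of a closed surface satisfies (2). So does an infinite fundamental group of a closed three-manifold: by geometrization and the theorems of Hempel \cite{Hem} and Agol \cite{Ago}, it is residually finite and has a subgroup of finite index with positive first Betti number (see \cite{AFW}).
\end{proof}

\section{Final remarks and open questions}

The assumptions on the dimension, on compactness and on stationarity cannot be dropped from Theorem~\ref{thm:main}. The flat cylinder $\R\times S^1$ has one closed geodesic, and Minkowski space has none. The metric $-\mathrm d\theta^2+e^{2\theta}|\cdot|^2$ on $\R\times S$ has compact Cauchy surfaces and no closed geodesics, since $\ddot\theta=-e^{2\theta}|\dot x|^2$ along a geodesic. The symmetry $r$ is also essential in Section~\ref{sec:towers}: a single Randers metric on a sphere may have finitely many closed geodesics, by Katok's examples \cite{Zil}.

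We have not treated the other simply connected Cauchy surfaces that escape the theorem of \cite{BMP}, such as the complex projective spaces. For these one would need substitutes for Proposition~\ref{prop:mean} and for Lemmas~\ref{lem:basis} and \ref{lem:torsion}. The Riemannian result of \cite{CDZ} suggests that they exist, and we conjecture that Theorem~\ref{thm:main} holds whenever $\pi_1(S)$ is finite.

Finally, our proof gives no lower bound for the number of closed geodesics of length at most $t$. It would be interesting to find one, and to determine which continuous even functions occur as the mean level $\alpha$ of a stationary metric on $\R\times S^n$.

\end{document}
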